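\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ten}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Cohomology and invertibility in Fourier--Stieltjes algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

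\begin{abstract}
We compute the \v{C}ech cohomology of the Gelfand spectrum of the Fourier--Stieltjes algebra $B(G)$ for every locally compact group $G$. It is a direct sum of compactly supported cohomology groups of locally compact completions of open subgroups of $G$. In degree zero this is the Cohen--Host idempotent theorem. In degree one it determines all invertible elements of $B(G)$: each is an exponential times finitely many explicit factors, built from characters and real-valued homomorphisms of open subgroups. For abelian $G$ these are theorems of J.~L.~Taylor from 1971. Our arguments are set in co-commutative Hopf--von Neumann algebras. The main analytic step shows that every critical projection carries an isometric copy of a Fourier algebra. It also shows that $A(G)$ is the smallest closed translation-invariant subalgebra of $B(G)$ with spectrum $G$.
\end{abstract}

\maketitle

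\section{Introduction}

Much of abstract harmonic analysis concerns the way a group, or a quantum group $\G$, is reflected in its convolution and multiplier algebras. Crann and Neufang \cite{CN} recently merged the two dual convolutions of trace class operators into one Banach algebra, and recovered the completely bounded multipliers of $L^1(\G)$ and $L^1(\widehat{\G})$ as module maps over it. When $\G$ is the dual of an amenable non-discrete group $G$, their left module maps form the Fourier--Stieltjes algebra $B(G)$ \cite[Theorem 5.2]{CN}. Even in this co-commutative case, a basic question about the multiplier algebra has remained unanswered: what are its invertible elements?

The difficulty lies in the spectrum $\sigma(B(G))$, which is usually enormous. Already for $G=\R$, a function in $B(G)$ can be bounded away from zero without being invertible. For abelian $G$, where $B(G)$ is the measure algebra of the dual group, Taylor \cite{T2,T3} discovered that the \emph{cohomology} of the spectrum can nevertheless be computed. This extended Cohen's idempotent theorem \cite{Co} to all degrees and gave a factorization of invertible measures. For general $G$, Walter \cite{W} developed the semigroup structure of the spectrum, Host \cite{H} found the idempotents, and Ilie and Spronk \cite{IS} introduced the spine, a non-abelian version of the subalgebra in Taylor's theorem. Thamizhazhagan \cite{Th} obtained Taylor's factorization for certain classes of groups, including many totally minimal groups and the $ax+b$ group. To our knowledge, no positive degree was known for general $G$.

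In this paper we treat all groups and all degrees. A \emph{local completion} of $G$ is a continuous homomorphism $\theta:H\to L$, with dense range, from an open subgroup of $G$ to a locally compact group. We show in Theorem \ref{t:BG} that
$$H^d(\sigma(B(G)))\cong\bigoplus_{(H,\theta,L)}\ \bigoplus_{G/H}H^d_c(L),\qquad d\geq0,$$
where the outer sum runs over the maximal local completions. The case $d=1$ has a concrete meaning. Call a function on $G$ \emph{elementary} if, for some open subgroup $H$ and some $g\in G$, it equals $1$ off $gH$ and has one of the forms
$$x\mapsto\chi(g^{-1}x)\qquad\textnormal{or}\qquad x\mapsto\frac{\tau(g^{-1}x)-i}{\tau(g^{-1}x)+i}$$
on $gH$, where $\chi:H\to\T$ and $\tau:H\to\R$ are continuous homomorphisms. Theorem \ref{t:inv} says that the invertible elements of $B(G)$ are exactly the products
$$u=e^{w}u_1\cdots u_r,\qquad w\in B(G),\quad u_1,\dots,u_r\textnormal{ elementary}.$$

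We follow Taylor's plan, which has a topological half and an analytic half. The notion of a critical point, and the deformation of the spectrum by powers of positive characters, are his. The topological half (Theorem \ref{t:coh}) says that critical projections carry all the cohomology. Since positive characters no longer commute, we work with closed left ideals of the spectrum and show that the irreducible ones are principal. The analytic half (Theorem \ref{t:fourier}) says that each critical projection carries a Fourier algebra. Taylor's proof \cite{T1,T3} rests on the structure of abelian groups and on the Fourier--Laplace transform. We replace it by the construction of an idempotent in a Banach algebra which combines pointwise multiplication with convolution, and which acts by compact operators. This construction is in the spirit of semiclassical proofs of the index theorem and of Bost's Oka principle \cite{B}, but uses neither.

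Section 2 collects background. The two halves of the argument occupy sections 3 and 4. In section 5 we apply them to $B(G)$, and section 6 lists some questions left open.

\section{Preliminaries}

\subsection{Commutative Banach Algebras}

We write $H^d$ for \v{C}ech cohomology with integer coefficients and $\tH^d$ for its reduced version. If $X$ is locally compact, $X^+=X\cup\{\infty\}$ is its one-point compactification and $H^d_c(X)=\tH^d(X^+)$. For compact Hausdorff spaces we use homotopy invariance, continuity under inverse limits, the exact sequence of a closed subset, and the Mayer--Vietoris sequence of two closed subsets \cite{ES}. We also use the following fact:
\begin{equation}\label{e:close}
\textnormal{if }\phi_i:X\to X\textnormal{ converge uniformly to the identity and }\alpha\in H^d(X),\textnormal{ then }\phi_i^*\alpha=\alpha\textnormal{ eventually.}
\end{equation}
It holds because $\alpha$ is pulled back from a finite polyhedron, and sufficiently close maps into a finite polyhedron are homotopic.

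Let $A$ be a unital commutative Banach algebra. Two classical theorems connect $A$ with the topology of its spectrum $\sigma(A)$ \cite[Chapter III]{Ga}. By \emph{Shilov's theorem}, the indicator of every clopen subset of $\sigma(A)$ is the Gelfand transform of an idempotent. By the \emph{Arens--Royden theorem}, the Gelfand transform induces an isomorphism
$$A^{-1}/\exp A\cong H^1(\sigma(A)),$$
where the right side is viewed as the group of homotopy classes of maps into $\C\setminus\{0\}$.

\begin{lem}\label{l:exp}
Let $\mathcal{C}\subseteq A$ be compact and $\gamma\in\R$. If $\re\hat a>\gamma$ on $\sigma(A)$ for every $a\in\mathcal{C}$, then $\sup_{a\in\mathcal{C}}\norm{e^{-ma}}=O(e^{-\gamma m})$ as the integer $m$ tends to infinity.
\end{lem}

\begin{proof}
For $a\in\mathcal{C}$ the element $e^{\gamma-a}$ has spectral radius less than one, so some power of it has norm less than one. The same power works on a neighbourhood of $a$, and so all powers are uniformly bounded on a neighbourhood of $a$. Now use compactness.
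\end{proof}

\subsection{Co-commutative Hopf--von Neumann Algebras}

Throughout, $M$ is a von Neumann algebra and $\Gamma:M\to M\overline{\ten}M$ is a normal unital $*$-homomorphism which is co-associative and invariant under the flip. No Haar weights are assumed. The predual $M_*$ is then a commutative Banach algebra. Put
$$\cS=\{s\in M:\Gamma(s)=s\ten s\}.$$
These are the multiplicative functionals on $M_*$, including $0$. Thus $\cS$ is a weak* compact set of contractions, closed under products and adjoints, and $\sigma(M_*)=\cS\setminus\{0\}$. We give $\cS$ the weak* topology and the base point $0$. The algebra $M_*$ is semisimple exactly when $\cS$ spans a weak* dense subspace of $M$.

\begin{example}
If $M=VN(L)$ for a locally compact group $L$, then $M_*$ is the Fourier algebra $A(L)$, whose spectrum is $L$ \cite{E}. If $M=W^*(G)$ is generated by the universal representation of $G$, then $M_*=B(G)$. We regard elements of $G$ as unitaries in $\cS$. Taylor's convolution measure algebras correspond to commutative $M$.
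\end{example}

For a positive contraction $h$, let $h^0$ be its support projection and $h^\infty$ its spectral projection at $1$. The path $t\mapsto h^t$ is strongly continuous on $[0,\infty]$. The next lemma is essentially due to Walter \cite{W}.

\begin{lem}\label{l:polar}
Let $s,h\in\cS$ with $h\geq0$.
\begin{enumerate}
\item If $s=v|s|$ is the polar decomposition, then $v,|s|\in\cS$. Also $h^t\in\cS$ for all $t\in[0,\infty]$.
\item $s\in\cS h$ if and only if $s^*s\leq h^2$.
\item If $t_i\to t$ strongly in $\cS$, then $st_i\to st$ weak*, uniformly in $s\in\cS$.
\end{enumerate}
\end{lem}

\begin{proof}
Polar decompositions and the powers $h^t$ are preserved by $\Gamma$ and by tensor squares, which gives (1). If $s^*s\leq h^2$, there is a contraction $t\in M$ with $s=th$ and $t=th^0$. The operators $\Gamma(t)$ and $t\ten t$ agree on the range of $h\ten h$ and vanish on its kernel, so $t\in\cS$. The converse in (2) is clear. Finally, (3) follows from $|\la s(t_i-t)\zeta,\zeta'\ra|\leq\norm{(t_i-t)\zeta}\norm{\zeta'}$.
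\end{proof}

\section{Critical Projections and Cohomology}

A nonzero projection $p\in\cS$ is \emph{critical} if it is an isolated point of $\{h\in\cS:0\leq h\leq p\}$. Note that a net in this set converges to $p$ weak* if and only if it does so strongly. For critical $p$ we set
$$X_p=\{v\in\cS:v^*v=p\},\qquad L_p=\{v\in\cS:v^*v=vv^*=p\},$$
and we define $\kappa_p:\cS\to X_p^+$ by $\kappa_p(s)=sp$ if $sp\in X_p$, and $\kappa_p(s)=\infty$ otherwise. An \emph{ideal} will mean a nonempty closed set $F\subseteq\cS$ with $\cS F\subseteq F$. Every ideal contains $0$.

\begin{lem}\label{l:critical}
Let $p$ be critical.
\begin{enumerate}
\item $X_p$ is open in $\cS p$, and $L_p$ is open in $p\cS p$. Hence $\kappa_p$ is continuous and $L_p$ is a locally compact group.
\item If $v\in X_p$ and $s\in\cS$, then $sp\in vL_p$ if and only if $v^*sp\in L_p$. Hence $X_p$ is a disjoint union of open cosets $vL_p$.
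\item If $F$ is an ideal and $p\notin F$, then $\kappa_p(F)=\{\infty\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $s_i\to v\in X_p$ with $s_i\in\cS p$. Then $\norm{p\zeta}\geq\norm{s_i\zeta}$ and $\liminf\norm{s_i\zeta}\geq\norm{p\zeta}$ for every vector $\zeta$. So $s_i^*s_i\to p$, and therefore $s_i^*s_i=p$ eventually. For $L_p$, apply this to $s_i$ and to $s_i^*$. Being the unitary group of $pMp$ intersected with $\cS$, the set $L_p$ is a topological group.

(2) If $v^*sp\in L_p$, then $\norm{v^*sp\zeta}=\norm{p\zeta}\geq\norm{sp\zeta}$ for all $\zeta$, whence $sp=v(v^*sp)$. The converse is clear.

(3) If $s\in F$ and $ps^*sp=p$, then $p=ps^*s\in F$, because $s$ is a contraction.
\end{proof}

\begin{lem}\label{l:principal}
Suppose that an ideal $F$ is not the union of two smaller ideals. Then $F=\cS h$ for some positive $h\in\cS$.
\end{lem}

\begin{proof}
For a vector $\zeta$, let $m_\zeta=\sup_{s\in F}\norm{s\zeta}$. If $0\leq r<m_\zeta$, then $\{s\in F:\norm{s\zeta}\leq r\}$ is an ideal strictly smaller than $F$. Finitely many such ideals cannot cover $F$. Hence there is a net $(s_i)$ in $F$ with $\norm{s_i\zeta}\to m_\zeta$ for every $\zeta$. By polarization, $s_i^*s_i$ converges weakly to an operator $h^2$, with $h\geq0$, and $s^*s\leq h^2$ for all $s\in F$. Since $h^2-s_i^*s_i\geq0$, the convergence is strong, and so $|s_i|\to h$ strongly. By Lemma \ref{l:polar}(1) each $|s_i|$ lies in $F$. Thus $h\in F$, and Lemma \ref{l:polar}(2) gives $F=\cS h$.
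\end{proof}

For an ideal $F$, define
$$\cH^d(F)=\bigoplus_{p\in F\textnormal{ critical}}H^d_c(X_p),\qquad\iota_F=\sum_p(\kappa_p|_F)^*:\cH^d(F)\to\tH^d(F).$$
By Lemma \ref{l:critical}(3), restricting $\iota_F(\beta)$ to a smaller ideal $F'$ amounts to discarding the components of $\beta$ with $p\notin F'$.

\begin{thm}\label{t:coh}
The map $\iota_F$ is an isomorphism for every ideal $F$ and every $d\geq0$. In particular,
$$H^d_c(\sigma(M_*))\cong\bigoplus_{p\textnormal{ critical}}H_c^d(X_p).$$
\end{thm}

\begin{proof}
We use induction on $d$, for all ideals at once. Assume surjectivity in degree $d-1$, which is vacuous for $d=0$. It implies that
\begin{equation}\label{e:extend}
\textnormal{every class of degree }d-1\textnormal{ on an ideal extends to any larger ideal.}
\end{equation}
For critical $p$ the set $F_p=\cS p\setminus X_p$ is an ideal, and there is an exact sequence
\begin{equation}\label{e:les}
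\tH^{d-1}(\cS p)\to\tH^{d-1}(F_p)\to H^d_c(X_p)\xrightarrow{\ \kappa_p^*\ }\tH^d(\cS p)\to\tH^d(F_p).
\end{equation}
By (\ref{e:extend}), the map $\kappa_p^*$ in this sequence is injective. Given a nonzero $\beta\in\cH^d(F)$, choose $p$ minimal among the finitely many projections with $\beta_p\neq0$. The restriction of $\iota_F(\beta)$ to $\cS p$ is $\kappa_p^*\beta_p\neq0$. So $\iota_F$ is injective.

Suppose that some $\alpha\in\tH^d(F_0)$ is not in the range of $\iota_{F_0}$. Call an ideal $F\subseteq F_0$ \emph{bad} if $\alpha|_F$ is not in the range of $\iota_F$. Equivalently, no class $\alpha-\iota_{F_0}(\beta)$ vanishes on $F$. By continuity of \v{C}ech cohomology, the intersection of a chain of bad ideals is bad. So there is a minimal bad ideal $F$, and $F\neq\{0\}$. We now replace $\alpha$ by $\alpha|_F$.

Suppose $F=F_1\cup F_2$ with smaller ideals $F_j$, and write $\alpha|_{F_j}=\iota_{F_j}(\beta_j)$. By injectivity, $\beta_1$ and $\beta_2$ have the same components at projections in $F_1\cap F_2$, so together they define $\beta\in\cH^d(F)$. The class $\alpha-\iota_F(\beta)$ vanishes on $F_1$ and on $F_2$. It is therefore in the range of the Mayer--Vietoris boundary map on $\tH^{d-1}(F_1\cap F_2)$. That map is zero by (\ref{e:extend}), which contradicts the badness of $F$. By Lemma \ref{l:principal}, we conclude that $F=\cS h$ with $h\geq0$.

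Put $p=h^\infty$. By Lemma \ref{l:polar}, the maps $s\mapsto sh^t$, $t\in[0,\infty]$, form a deformation retraction of $F$ onto $\cS p$. A class which vanishes on $\cS p$ thus vanishes on $F$. Hence $\cS p$ is bad, and $F=\cS p$ by minimality.

Suppose that $p$ is not critical. Choose $h_i\in\cS$ with $0\leq h_i\leq p$, $h_i\neq p$ and $h_i\to p$ strongly. The maps $\phi_i(s)=sh_i$ converge uniformly to the identity of $F$. By (\ref{e:close}) we may fix $i$ with $\phi_i^*\alpha=\alpha$. The range $\cS h_i$ of $\phi_i$ is smaller than $F$, so $\alpha$ agrees with $\iota_F(\beta)$ on it for some $\beta\in\cH^d(\cS h_i)$. Every projection $q\in\cS h_i$ satisfies $h_iq=q$, so $\kappa_q\circ\phi_i=\kappa_q$ when $q$ is critical. Therefore
$$\alpha=\phi_i^*\alpha=\phi_i^*\iota_F(\beta)=\iota_F(\beta),$$
a contradiction.

So $p$ is critical. Since $F_p$ is not bad, some class $\alpha-\iota_F(\beta)$ vanishes on $F_p$. By (\ref{e:les}) it lies in the range of $\kappa_p^*$. This final contradiction proves surjectivity.
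\end{proof}

\section{Fourier Algebras at Critical Projections}

Throughout this section $M_*$ is semisimple. Our goal is to realize the functions $f\circ\kappa_p$, for $f\in A(L_p)$, as elements of $M_*$.

Replacing $M$ by $pMp$ replaces $\cS$ by $p\cS p$, and $u\mapsto u(p\,\cdot\,p)$ embeds $(pMp)_*$ isometrically in $M_*$. Until Theorem \ref{t:fourier} we therefore assume that $p=1$ is critical. Then $L=L_1$ is an open subset of $\cS$. We view the unitization $\cB=M_*\oplus\C1$ as an algebra of continuous functions on its spectrum $\cS$. Functions in $C_0(L)$ are extended to $\cS$ by zero. Left and right translations by $L$ are isometric, strongly continuous actions by automorphisms of $\cB$, and we write $(\rho_gu)(s)=u(sg)$.

By the Gleason--Yamabe theorem \cite{MZ}, $L$ has an open subgroup $L_0$ in which every identity neighbourhood contains a compact normal subgroup $K$ with $\Lambda=L_0/K$ a Lie group. For such $K$, the group $\Lambda$ acts on the algebra $\cB^K$ of right $K$-invariant elements. An element of $\cB^K$ is \emph{smooth} if it is a smooth vector for this action. We identify functions on $\Lambda$ with functions on $L_0$, and put $n=\dim\Lambda$.

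We start with a quantitative form of Rossi's local maximum modulus principle \cite[Chapter III]{Ga}.

\begin{lem}\label{l:local}
Let $U\subseteq\cS$ be open, $u\in\cB$ and $r>0$, and suppose $|u|<r$ on $\partial U$. Then there are $u_m\in\cB$ with $\norm{u_m-1_Uu^m}_\infty=O(r^m)$.
\end{lem}

\begin{proof}
Let $T=\{s:|u(s)|\geq r\}$. We may assume that $T$ is nonempty. The Banach algebra of power series $\sum b_kz^k$ with $b_k\in\cB$ and $\sum\norm{b_k}<\infty$ has spectrum $\cS\times\{|z|\leq1\}$. Its quotient by the closed ideal generated by $uz-r$ has spectrum $T$, in which $U\cap T$ is clopen. Shilov's theorem gives such a series with
$$\sum_kb_k(s)\,r^ku(s)^{-k}=1_U(s),\qquad s\in T.$$
Put $u_m=\sum_{k\leq m}b_kr^ku^{m-k}$. On $T$ we have $|u_m-1_Uu^m|\leq r^m\sum\norm{b_k}$. Off $T$, both $u_m$ and $u^m$ are $O(r^m)$.
\end{proof}

\begin{prop}\label{p:uniform}
The uniform closure of $\cB$ in $C(\cS)$ contains $C_0(L)$.
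\end{prop}

\begin{proof}
The closure is invariant under left translations, and $K$ may be taken arbitrarily small. So it suffices to approximate a function $\varphi\in C_c(\Lambda)$. If $n=0$, then $K$ is clopen in $\cS$ and Shilov's theorem applies. Assume $n\geq1$.

Let $p_K=\int_Kk\,dk\in M$. We claim that the representation of $\Lambda$ on the range of the projection $p_K$ is faithful. Let $g\in L_0\setminus K$ and $C=K\cup gK$. The spectrum of the closure of $\cB|_C$ in $C(C)$ is
$$\widehat C=\{s\in\cS:|u(s)|\leq\max\nolimits_C|u|\textnormal{ for all }u\in\cB\}.$$
If $x\in L\setminus C$, then by compactness and averaging there is a normal state $\om$ with $\re\om(x^*s)<1$ for all $s\in C$. The function $s\mapsto1+\om(x^*s)$ shows that $x\notin\widehat C$. Hence $\widehat C\cap L=C$, and $K$ is clopen in $\widehat C$. By Shilov's theorem there is $u\in\cB$ with $|u-1|<\frac12$ on $K$ and $|u|<\frac12$ on $gK$. Averaging over $K$ gives $gp_K\neq p_K$, as claimed.

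Next, the differentials at $1$ of the smooth elements of $\cB^K$ fill the complexified cotangent space of $\Lambda$. Otherwise some nonzero complex tangent vector $X+iY$ annihilates them all. Apply it to the vector functional of a smooth vector $\zeta$ in the range of $p_K$. Both $\la X\zeta,\zeta\ra$ and $\la Y\zeta,\zeta\ra$ are purely imaginary, so both vanish. Thus $X$ and $Y$ act as zero, contrary to faithfulness.

We can therefore choose smooth $f_1,\dots,f_n\in\cB^K$ with $f_i=x_i+O(|x|^2)$ in exponential coordinates at $1$. Let $u=\exp(-\sum f_i^2)$. Let $U\subseteq L_0$ be the preimage of an open coordinate ball so small that $|u|\leq e^{-|x|^2/2}$ on its closure. By Lemma \ref{l:local}, the uniform distance from $v_m=m^{n/2}1_Uu^m$ to $\cB$ tends to zero. The functions $v_m$ are bounded in $L^1(L_0)$ and concentrate at $K$. After rescaling the coordinates, dominated convergence shows that their integrals tend to a constant $c>0$. With a right Haar measure on $L_0$, suitably normalized, it follows that
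$$\int_{L_0}\varphi(g)\,v_m(sg^{-1})\,dg\to c\,\varphi(s)$$
uniformly for $s\in\cS$. The distance from the left side to $\cB$ tends to zero, which completes the proof.
\end{proof}

Let $I=\{u\in\cB:u=0\textnormal{ on }\cS\setminus L\}$. This is a closed ideal of $\cB$, invariant under translations by $L$ and contained in $M_*$. So far we do not know that it is nonzero. We form $L^2(L)$ with a right Haar measure.

\begin{prop}\label{p:L2}
There is a nonzero $u\in I$ with $u|_L\in L^2(L)$.
\end{prop}

\begin{proof}
Fix $K$. If $n=0$ take $u=1_K$, so assume $n\geq1$. Let $X_1,\dots,X_n$ be a basis of left invariant vector fields on $\Lambda$. We orient $\Lambda$, and normalize its left Haar measure $dg$, by the dual volume form. The space $\cE=L^1(\Lambda,\cB^K)$ is a Banach algebra and a left $\cB^K$-module under
$$(kk')(g)=\int k(h)\,\rho_h\big(k'(h^{-1}g)\big)\,dh,\qquad(bk)(g)=b\,k(g).$$
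It acts contractively by $\pi(k)v=\int k(g)\rho_g(v)\,dg$ on $\cB^K$, on $C(\cS)^K$ and on $L^2(L)^K$. We will construct an idempotent in $\cE$. For $w\in\C^n$ or $\cB^n$ write $Q(w)=\sum w_i^2$.

\smallskip
\emph{Step 1: a real model.} There is a smooth map $f:\Lambda\to\R^n$ which equals a nonzero constant outside a compact set and has exactly two zeros $z_+,z_-$, with positive and negative Jacobian respectively. Indeed, in a chart onto $\R^n$ take $(|x|^2-1,x_2,\dots,x_n)$ for $|x|\leq2$, and continue it to a constant while keeping the first coordinate positive. Extend $f$ to $\cS$ by that constant.

Choose a closed coordinate ball $D$ centred at $1\in\Lambda$, so small that $f$ embeds $z_\pm D$ diffeomorphically and $z_\mp\notin z_\pm D^2$. Let $C$ be the compact set of pairs $(h,g)\in D\times D^2$ for which $g$ or $h^{-1}g$ lies outside the interior of $D$. For $s\in\cS$ define
\begin{align*}
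E_1&=Q(f(s))+2Q(f(sh))+Q(f(sg)),&&(h,g)\in C,\\
E_2&=Q(f(s))+2\sum_{j=\pm}Q\big((1-t_j)f(sg_j)+t_jf(z_jg_j)\big),&&t_j\in[0,1],\ g_j\in\partial D.
\end{align*}
Both are strictly positive. Indeed, $f(s)=0$ forces $s$ to lie over some $z_j$. In that case $E_1=0$ would force $h=g=1$, and $E_2\geq2Q(f(z_jg_j))>0$.

For $m\geq1$ consider the closed holomorphic $n$-form
$$\Omega=c_m\,e^{-2mQ(w)}\,dw_1\wedge\dots\wedge dw_n,\qquad c_m=(2m/\pi)^{n/2},$$
and let $\lambda_\pm$ be the integral over $D$ of its pullback by $g\mapsto f(z_\pm g)$. Up to sign, this is the Gaussian measure of a fixed neighbourhood of $0$ in $\R^n$. We can thus choose $\delta>0$, independent of $m$, such that
$$\lambda_\pm=\pm1+O(e^{-\delta m}),\qquad E_1>2\delta,\qquad E_2>2\delta,\qquad Q(f)>2\delta\textnormal{ on }\cS\setminus L.$$

\smallskip
\emph{Step 2: passing to $\cB$.} Put $\varepsilon=\delta/30$. By Proposition \ref{p:uniform}, followed by averaging over $K$ and mollifying on $\Lambda$, we can approximate $f$ uniformly on $\cS$ by an $n$-tuple $F$ of smooth elements of $\cB^K$. Choose $F$ so close that substituting it for $f$ in all terms involving $s$ changes each of $Q(f(s))$, $E_1$ and $E_2$ by less than $\varepsilon$. The tuple $F$ is now fixed, and only $m$ varies. Define
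$$q=Q(F),\qquad J=\det(X_iF_j),\qquad\xi=e^{-mq},\qquad\eta=c_mJe^{-mq},$$
$$Z=\int_D\rho_h(\xi\eta)\,dh\in\cB^K,\qquad k(g)=1_D(g)\,\xi\,\rho_g(\eta).$$
Write $N=e^{3\varepsilon m}$, so that $e^{-\delta m}=N^{-10}$ and $c_m^2=O(N)$. Since $\re q>-\varepsilon$, Lemma \ref{l:exp} shows that $\xi$, $\eta$, $Z$ and $k$ all have norm $O(N)$.

By direct calculation,
$$(k^2-Zk)(g)=c_m^2\int_D\big(1_D(h^{-1}g)-1_D(g)\big)\,\rho_h(J)\rho_g(J)\,e^{-m(q+2\rho_hq+\rho_gq)}\,dh.$$
The integrand vanishes unless $(h,g)\in C$. On $C$, the elements $q+2\rho_hq+\rho_gq$ form a compact subset of $\cB$ and have real part greater than $\delta$. By Lemma \ref{l:exp},
\begin{equation}\label{e:k2}
\norm{k^2-Zk}=O(N^{-9}).
\end{equation}

Next, $Z$ is the integral over $D$ of the pullback of $\Omega$ by $g\mapsto\rho_gF$. For $j=\pm$ consider the homotopy
$$\Phi_j:[0,1]\times D\to\cB^n,\qquad\Phi_j(t,g)=(1-t)\rho_gF+tf(z_jg).$$
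Stokes' theorem, applied at each point of $\cS$, gives
$$Z-\lambda_j=c_m\int_{[0,1]\times\partial D}e^{-2mQ(\Phi_j)}\,B_j,$$
where $B_j$ is a continuous $\cB$-valued $n$-form independent of $m$. Multiply these two identities together, and then by $\xi$. The exponent is $-m$ times $q+2Q(\Phi_+)+2Q(\Phi_-)$, which ranges over a compact subset of $\cB$ and has real part greater than $\delta$. Lemma \ref{l:exp} gives $\norm{(Z-\lambda_+)(Z-\lambda_-)\xi}=O(N^{-9})$. Using the estimate for $\lambda_\pm$, we obtain
\begin{equation}\label{e:Z2}
\norm{(Z^2-1)\xi}=O(N^{-8}).
\end{equation}

\smallskip
\emph{Step 3: the idempotent.} The identity
$$k^3-k=(k^2-Zk)k+Z(k^2-Zk)+(Z^2-1)k,$$
with (\ref{e:k2}) and (\ref{e:Z2}), shows that $\norm{k^3-k}=O(N^{-7})$. So $a=k^2$ satisfies $\norm{a^2-a}=O(N^{-6})$. For large $m$ the element
$$e=\tfrac12+\big(a-\tfrac12\big)\big(1+4(a^2-a)\big)^{-1/2}$$
is an idempotent in $\cE$, and $\norm{e-a}=O(N^{-4})$.

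We have $\pi(k)\xi=Z\xi$. By (\ref{e:k2}) and (\ref{e:Z2}), $\norm{\pi(a)\xi-\xi}=O(N^{-8})$, and hence $\norm{\pi(e)\xi-\xi}=O(N^{-3})$. On the other hand, $|\xi(z_+)|\geq e^{-\varepsilon m}\geq N^{-1}$. So $u=\pi(e)\xi$ is nonzero for large $m$.

Restriction to the invariant compact set $\cS\setminus L$ gives a contractive homomorphism $\cE\to L^1(\Lambda,C(\cS\setminus L)^K)$. Since $\re q>\delta$ on this set, the images of $k$, $a$ and $e$ tend to zero in norm. An idempotent of norm less than one is zero. So for large $m$, which we now fix, $e$ takes values in $I$, and $u\in I$.

\smallskip
\emph{Step 4: compactness.} If $\varphi\in C_c(\Lambda)$ and $b\in C_0(L)^K$, the operator $v\mapsto b\int\varphi(g)\rho_g(v)\,dg$ is compact on $C_0(L)^K$ by the Arzel\`a--Ascoli theorem. The restriction $P$ of $\pi(e)$ to $C_0(L)^K$ is a norm limit of finite sums of such operators. It is thus a compact idempotent, and so has finite rank. Its range is therefore already the image of the dense subspace $C_c(L)^K$. That image lies in $L^2(L)$, because $\pi(e)$ is bounded on $L^2(L)^K$. As $u=Pu$, the proof is complete.
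\end{proof}

We now return to an arbitrary critical projection.

\begin{thm}\label{t:fourier}
Suppose that $M_*$ is semisimple and $p$ is critical. For every $f\in A(L_p)$ there is a unique $u\in M_*$ such that, for $s\in\cS$,
$$u(s)=\begin{cases}f(psp)&\textnormal{if }psp\in L_p,\\0&\textnormal{otherwise.}\end{cases}$$
Moreover, $\norm{u}=\norm{f}_{A(L_p)}$.
\end{thm}

\begin{proof}
Uniqueness follows from semisimplicity. As above, we may assume $p=1$.

We first show that restriction $I\to B(L)$ is isometric. Let $M_L$ be the weak* closed span of $L$. The norm of $u|_L$ in $B(L)$ is the norm of $u|_{M_L}$ \cite{E}. If $u\in I$ and $s\in\cS\setminus L$, then $u$ vanishes on $sL$, hence on $sM_L$. So $u(\,\cdot\,y)\in I$ for all $y\in M_L$. By polar decomposition there is a partial isometry $w\in M_L$ such that $u'=u(\,\cdot\,w^*)$ is positive on $M_L$ and $u=u'(\,\cdot\,w)$ on $M_L$. Both sides of the last equality lie in $I$, so they agree on $\cS$, and hence on $M$.

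For $s,t\in\cS$, we have $s^*t\in L$ only if $s$ is an isometry and $t\in sL$. Write an element $x$ of the span of $\cS$ as $x_0+\sum v_jy_j$. Here the $v_j$ are isometries in distinct cosets $v_jL$, the $y_j$ lie in the span of $L$, and $x_0$ is a combination of non-isometries. Then $u'(x^*x)=\sum u'(y_j^*y_j)\geq0$. By Kaplansky's density theorem $u'$ is positive on $M$. Therefore $\norm{u}\leq\norm{u'}=u'(1)\leq\norm{u|_{M_L}}$, as required.

So we may view $I$ as a closed subspace of $B(L)$. The closure of $I\cap L^2(L)$ in $L^2(L)$ is invariant under right translations. By Proposition \ref{p:uniform} it is invariant under multiplication by $C_0(L)$, and by Proposition \ref{p:L2} it contains a nonzero continuous function. Hence it contains $C_c(L)$, and is all of $L^2(L)$. For $\zeta\in I\cap L^2(L)$ and $\varphi\in C_c(L)$, the coefficient
$$x\mapsto\la\rho_x\zeta,\varphi\ra=\int_L\zeta(yx)\overline{\varphi(y)}\,dy$$
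of the right regular representation is an integral of left translates of $\zeta$, so it lies in $I$. These coefficients span a dense subspace of $A(L)$. Thus $A(L)\subseteq I$.
\end{proof}

For abelian groups, the next result is Taylor's theorem on $L$-subalgebras \cite{T1}.

\begin{cor}\label{c:sub}
Let $G$ be a locally compact group. Let $A$ be a closed subalgebra of $B(G)$, invariant under left and right translations, such that evaluation is a homeomorphism of $G$ onto $\sigma(A)$. Then $A(G)\subseteq A$, and $A/A(G)$ is a radical algebra.
\end{cor}

\begin{proof}
By invariance, $A$ is the predual of $M=zW^*(G)$ for a central projection $z$. Since $A$ is an algebra, $x\mapsto(z\ten z)\Gamma(x)$ is a unital co-multiplication on $M$ dual to its product. By hypothesis $\cS=zG\cup\{0\}$. So the unit $z$ is critical and $L_z\cong G$, and Theorem \ref{t:fourier} gives $A(G)\subseteq A$. No point evaluation vanishes on $A(G)$, so the quotient has no characters.
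\end{proof}

\section{Invertible Elements of $B(G)$}

In this section $G$ is a locally compact group and $M=W^*(G)$. As $B(G)$ is unital, $0$ is isolated in $\cS$, and $\tH^d(\cS)=H^d(\sigma(B(G)))$.

Given a local completion $c=(H,\theta,L)$, let $A_c\subseteq B(G)$ consist of the functions $f\circ\theta$, $f\in A(L)$, extended by zero off $H$. The algebra $A_c$ determines $c$ up to isomorphism: $H$ is the complement of its common zero set, $L$ is its spectrum, and $\theta$ is evaluation. We say that $c$ is \emph{maximal} if $A_c$ is maximal among these subalgebras. For a critical projection $p$, put
$$H_p=\{g\in G:pgp\in L_p\},\qquad\theta_p(g)=pgp,\qquad c_p=(H_p,\theta_p,L_p).$$

\begin{prop}\label{p:completion}
The map $p\mapsto c_p$ is a bijection from the critical projections onto the isomorphism classes of maximal local completions of $G$. Moreover, $Gp$ is dense in $X_p$, and the cosets of $L_p$ in $X_p$ are indexed by $G/H_p$.
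\end{prop}

\begin{proof}
By Lemma \ref{l:critical}, $H_p$ is open and $\theta_p(g)=gp$ on $H_p$. It follows that $H_p$ is a subgroup and $\theta_p$ is a continuous homomorphism. Let $O$ be a nonempty open subset of a coset $vL_p$. Choose a nonzero $f\in A(L_p)$ supported in $v^*O$, and let $u$ be given by Theorem \ref{t:fourier}. Then $u(v^*\,\cdot\,)$ is a nonzero element of $B(G)$, so it is nonzero at some $g\in G$. By Lemma \ref{l:critical}(2), $gp\in O$. This proves density, and in particular $c_p$ is a local completion. Also $gpL_p=g'pL_p$ exactly when $g^{-1}g'\in H_p$.

The elements given by Theorem \ref{t:fourier} are precisely those of $A_{c_p}$. If a nonzero $u$ lies in $A_{c_p}\cap A_{c_q}$, then $u(s)\neq0$ for some $s\in L_p$. So $qsq\in L_q$, and $q\leq s^*s=p$. By symmetry $p=q$. It remains to show that every $A_c$ lies in some $A_{c_p}$.

Let $c=(H,\theta,L)$. Induce the representation $\lambda_L\circ\theta$ from $H$ to $G$, and let $\pi$ be the normal extension of the result to $M$. Its Hilbert space contains a copy $E$ of $L^2(L)$, and the coefficients with vectors in $E$ form $A_c$. Each $s\in\cS$ is multiplicative on $A_c\cong A(L)$. So the compression of $\pi(s)$ to $E$ is either $\lambda_L(\kappa(s))$ for some $\kappa(s)\in L$, or zero, in which case we put $\kappa(s)=\infty$. The map $\kappa:\cS\to L^+$ is continuous. If $\kappa(s)\in L$, the contractions $\pi(s)$ and $\pi(s)^*$ restrict to unitaries of $E$. Thus $\kappa^{-1}(L)$ is a $*$-semigroup on which $\kappa$ is a homomorphism.

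The closed semigroup $\kappa^{-1}(1)$ contains $h^\infty$ whenever it contains a positive $h$. In particular, with two projections $q,q'$ it contains $q\wedge q'=(qq'q)^\infty$. So it has a least projection $p$, and $h\geq p$ for all its positive elements $h$. For $h\in\cS$ with $0\leq h\leq p$ and $h\neq p$, we therefore have $\kappa(h)=\infty$. By continuity of $\kappa$, the projection $p$ is critical.

Similarly, $L'=p\cS p\cap\kappa^{-1}(L)$ is contained in $L_p$, so it is an open subgroup of $L_p$. The homomorphism $\kappa:L'\to L$ is proper, because $p\cS p$ is compact. Since $\kappa(pgp)=\kappa(g)$, we have $\theta_p^{-1}(L')=H$ and $\kappa\circ\theta_p=\theta$ on $H$. So $\kappa|_{L'}$ has dense range, and $L$ is the quotient of $L'$ by a compact normal subgroup. Hence $f\circ\kappa\in A(L_p)$ for $f\in A(L)$, and $A_c\subseteq A_{c_p}$.
\end{proof}

\begin{thm}\label{t:BG}
For every locally compact group $G$ and every $d\geq0$,
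$$H^d(\sigma(B(G)))\cong\bigoplus_{(H,\theta,L)}\ \bigoplus_{G/H}H^d_c(L),$$
where $(H,\theta,L)$ runs over the isomorphism classes of maximal local completions of $G$.
\end{thm}

\begin{proof}
Combine Theorem \ref{t:coh}, Lemma \ref{l:critical}(2) and Proposition \ref{p:completion}.
\end{proof}

\begin{example}
Take $d=0$. By Theorem \ref{t:coh}, the Gelfand transform of an idempotent in $B(G)$ is a finite integer combination of functions $1_C\circ\kappa_p$, with $C\subseteq X_p$ compact and open. Such a set $C$ is a finite disjoint union of cosets of a compact open subgroup of $L_p$. Restricting to $G$, we find that the idempotent is an integer combination of indicators of open cosets. This is the Cohen--Host theorem \cite{Co,H}.
\end{example}

To interpret degree one we need generators for $H^1_c(L)$.

\begin{lem}\label{l:H1}
Let $L$ be a locally compact group and $Y\subseteq L$ a dense subset. Then $H^1_c(L)$ is generated by the classes of maps $L^+\to\T$ which equal $\gamma(y^{-1}\,\cdot\,)$ on a coset $yC$ and $1$ elsewhere. Here $y\in Y$, $C$ is an open subgroup, and either
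\begin{enumerate}
\item $C$ is compact and $\gamma$ is a continuous character of $C$; or
\item $\gamma=(\tau-i)/(\tau+i)$ for a proper continuous homomorphism $\tau$ of $C$ onto $\R$.
\end{enumerate}
Each of these maps belongs to $1+A(L)$.
\end{lem}

\begin{proof}
With $K$ and $L_0$ as in section 4, we have $L^+=\varprojlim(L/K)^+$. So every class comes from some $L/K$. This space is a disjoint union of translates $y\Lambda^\circ$, $y\in Y$, of the identity component $\Lambda^\circ$ of $L_0/K$. By the Iwasawa--Malcev theorem \cite{Iw}, $\Lambda^\circ$ is homeomorphic to $C_0\times\R^r$ over $\Lambda^\circ/C_0\cong\R^r$, where $C_0$ is a connected maximal compact subgroup. Hence $H^1_c(\Lambda^\circ)=H^{1-r}(C_0)$, which vanishes for $r\geq2$.

If $r=0$, every class in $H^1(C_0)$ is represented by a character, as $C_0$ is a compact connected Lie group. If $r=1$, the generator is pulled back from $\Lambda^\circ/C_0\cong\R$. The connected group $\Lambda^\circ$ acts transitively on this line and preserves a Riemannian metric, so it acts by translations. This gives $\tau$, and $(t-i)/(t+i)$ represents a generator of $H^1_c(\R)$. In both cases, take $C$ to be the preimage of $\Lambda^\circ$ in $L_0$.

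The last assertion holds because $1/(t+i)\in A(\R)$, and because Fourier algebras are stable under lifting from quotients by compact normal subgroups and under extension by zero from open subgroups \cite{E}.
\end{proof}

\begin{thm}\label{t:inv}
Let $G$ be a locally compact group. An element $u\in B(G)$ is invertible if and only if
$$u=e^wu_1\cdots u_r$$
for some $w\in B(G)$ and some elementary functions $u_1,\dots,u_r$.
\end{thm}

\begin{proof}
Elementary functions lie in $B(G)$, since elements of $B(H)$ extend by zero for open $H$. The inverse of an elementary function is elementary: replace $\chi$ by $\overline\chi$, or $\tau$ by $-\tau$. So all such products are invertible.

Conversely, by Theorem \ref{t:coh}, Proposition \ref{p:completion} and Lemma \ref{l:H1}, the group $H^1(\sigma(B(G)))$ is generated by classes of maps of the form
$$s\mapsto\begin{cases}\gamma(pg^{-1}sp)&\textnormal{if }pg^{-1}sp\in C,\\1&\textnormal{otherwise,}\end{cases}$$
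where $p$ is critical, $g\in G$, and $C\subseteq L_p$ and $\gamma$ are as in the lemma. By Theorem \ref{t:fourier} and a left translation, this map is the Gelfand transform of an element of $B(G)$. Evaluating on $G$ shows that the element is elementary, with open subgroup $\theta_p^{-1}(C)$. So an invertible $u$ has the same class as a product of elementary functions. By the Arens--Royden theorem, their quotient is an exponential.
\end{proof}

A connected group has no proper open subgroups, which gives the following.

\begin{cor}
If $G$ is connected, the invertible elements of $B(G)$ are the functions
$$e^w\,\chi\,\prod_{j=1}^r\frac{\tau_j-i}{\tau_j+i},$$
where $w\in B(G)$, and $\chi:G\to\T$ and $\tau_j:G\to\R$ are continuous homomorphisms. If, in addition, the commutator subgroup of $G$ is dense, then every invertible element of $B(G)$ has a logarithm in $B(G)$.
\end{cor}

\section{Outlook}

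We close with some questions that our methods do not settle.
\begin{enumerate}
\item Crann and Neufang \cite{CN} propose an $L^p$-version of quantum group duality. Does Theorem \ref{t:inv} hold for the multiplier algebras of the Fig\`a-Talamanca--Herz algebras $A_p(G)$, or for $M_{cb}A(G)$? Once Proposition \ref{p:uniform} is available, the proof of Proposition \ref{p:L2} uses no von Neumann algebra. Section 3, however, depends on polar decomposition.
\item Does $K_*(B(G))$ split in the same way? Our induction on the degree does not apply to a periodic theory.
\item Is there an analogue of Theorem \ref{t:BG} for the measure algebra of a locally compact quantum group which is not co-commutative? That algebra is non-commutative, so $K$-theory would have to replace the cohomology of the spectrum.
\item Can the number of elementary factors in Theorem \ref{t:inv} be bounded in terms of $\norm{u}$ and $\norm{u^{-1}}$ alone?
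\end{enumerate}

\end{document}
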